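\documentclass[reqno]{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sd}{\operatorname{sd}}

\begin{document}
\title[Uniform second order correction for Fermions]{Second Order Corrections to Hartree--Fock Evolution for Weakly Interacting Fermions, Uniformly in Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ Fermions in $\R^3$ with a smooth two-body interaction in the mean field and semiclassical scaling, starting from a Slater determinant with a smooth Fermi surface. We correct the Hartree--Fock state by an exponential of particle-hole pairs, whose kernel $k$ solves the Riccati equation of the random phase approximation. For a coupling constant which is small but independent of $N$, we prove that the corrected state stays within $O(N^{-1/31})$ of the exact wave function, in norm and for all time. Approximations of this kind were known for Bosons, by the work of Chen and of Nam, Rademacher and Soffer. For Fermions, the known error bounds grow with time.
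\end{abstract}
\maketitle

\section{Introduction}

When atoms of half-integer spin (``Fermions'') are cooled in a trap, they fill the lowest one-particle levels and form a Fermi sea. Such gases have been produced since 1999 \cite{DJ}. They are usually observed by releasing the trap and imaging the cloud after a long expansion. One would therefore like a description of the many-body state which stays accurate for all time.

In the mean field regime, the antisymmetric wave function of $N$ spinless Fermions in 3d solves
\begin{equation}\label{eq:N}
i\hbar\partial_t\psi_t=H_N\psi_t,\qquad H_N=\sum_{j=1}^N\frac{p_j^2}{2}+\frac{\lambda}{N}\sum_{i<j}V(x_i-x_j),\qquad \psi_0=\Omega,
\end{equation}
where $\hbar=N^{-1/3}$ and $p=-i\hbar\nabla$. We take $V$ to be a real even Schwartz function, and $\Omega$ to be the Slater determinant of a rank $N$ projection $P$. The mean field approximation replaces $\psi_t$ by the Slater determinant of the projection $P_t$ which solves the Hartree--Fock equation
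\begin{equation}\label{eq:HF}
i\hbar\partial_tP_t=[\tfrac12p^2+\Phi_t-X_t,P_t],\qquad P_0=P.
\end{equation}
Here
\[
\rho_t(x)=P_t(x,x),\qquad \Phi_t=\tfrac{\lambda}{N}V*\rho_t,\qquad X_t(x,y)=\tfrac{\lambda}{N}V(x-y)P_t(x,y).
\]
This equation is globally well-posed \cite{BDF}.

Elgart, Erd\H{o}s, Schlein and Yau \cite{EESY} justified the mean field approximation for short times, and Benedikter, Porta and Schlein \cite{BPS} did so on every bounded time interval. See \cite{PP,PRSS,CLS} for other methods and for singular potentials. These results concern reduced density matrices. To approximate the wave function itself, one has to add correlations. Benedikter, Nam, Porta, Schlein and Seiringer \cite{BNPSS} achieved this by bosonization for states near the Fermi ball on a torus.

\begin{remark}
To our knowledge, it has been open whether the solution of \eqref{eq:N} admits a norm approximation which is uniform in time, for any fixed $\lambda\neq0$.
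\end{remark}

For Bosons, Grillakis, Machedon and Margetis \cite{GMM1,GMM2} obtained a norm approximation by adding a pair excitation kernel to the mean field state. Chen \cite{Chen} observed, for 3-body interactions, that the error can be bounded uniformly in time. His idea is that every error term is a product of dispersing objects. It can then be placed in $L^1_t(\R^+)$ by distributing space-time estimates among its factors. Nam, Rademacher and Soffer \cite{NRS} recently proved a uniform bound for Bosons with 2-body interactions.

In this paper we use Chen's idea to answer the Fermionic question for small $\lambda$. The obstacles which are specific to Fermions are described in subsection \ref{sec:comparison}.

\subsection{Fock Space Representation of The Problem}

We write $\|\cdot\|_2$ for the Hilbert norm of a function, a tensor or a Hilbert--Schmidt operator. Operator norms and norms of many-body vectors are written $\|\cdot\|$.

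\begin{definition}\label{def:adm}
A sequence of rank $N$ projections $P$ is admissible if there are $c>0$ and real functions $s=s_N$, bounded in the Schwartz space $\mathcal S(\R^6)$, with the following properties. First, $|s^2-1|+|\nabla s|\geqslant c$. Second, if $S$ is the semiclassical Weyl quantization of $s$ and $h=S^2-1$, then
\[
[P,S]=0,\qquad \mathbf 1(h>0)\leqslant P\leqslant\mathbf 1(h\geqslant0).
\]
\end{definition}

\begin{remark}
This covers the release of a trapped ideal gas. Let $W$ be smooth, with $W\geqslant c|x|^2-C$ and $|\partial^\alpha W|\leqslant C_\alpha\la x\ra^2$. Let $P$ project on the first $N$ eigenfunctions of $\frac12p^2+W$. By Weyl's law the $N$th eigenvalue $\mu_N$ has a limit $\mu$, which we assume to be a regular value of $W$. Choose $0\leqslant\chi\in C_0^\infty$, nonincreasing on $[\inf W,\infty)$, with $\chi'(\mu)<0$. The Weyl symbol of $\chi(\frac12p^2+W)$ equals the same function of the classical variables up to $O(\hbar)$ in $\mathcal S$ \cite[Chapter 8]{DS}. So we may take $S=\chi(\frac12p^2+W)/\chi(\mu_N)$.
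\end{remark}

\begin{definition}
Let $Q=1-P$. Let $\mathcal F$ be the Fermionic Fock space over $\mathfrak e=QL^2\oplus\overline{PL^2}$ (particles and holes), with creation operators $c_i^*$. For a tensor $r\in\mathfrak e^{\otimes m}$ of degree $m$, put
\[
c^*(r)=\sum r_{i_1\dots i_m}c_{i_1}^*\cdots c_{i_m}^*,\qquad c(r)=c^*(r)^*.
\]
The indices of a tensor are called its legs.
\end{definition}

As in \cite{BPS}, the particle-hole transformation identifies the $N$-body space with the subspace of $\mathcal F$ having equally many particles and holes. It sends $\Omega$ to the vacuum. Let $\cK=QL^2\otimes\overline{PL^2}$ be the space of Hilbert--Schmidt operators $K=QKP$. The second quantization $d\Gamma(K)$ of $K\in\cK$ becomes $c^*(K)$.

Fix
\[
t_*=\hbar^{-7/5},\qquad L=\lfloor N^{2/5}\rfloor .
\]
Let $U(t)$ be the one-particle propagator generated by $\frac12p^2+\Phi_t-X_t$ for $t\leqslant t_*$, and by $\frac12p^2$ for $t>t_*$. From now on $P_t=U(t)PU(t)^*$ for all $t\geqslant0$, and $\rho_t,\Phi_t,X_t$ are built from this $P_t$. With $\mathcal U=U^{\otimes N}$, the vector $\xi_t=\mathcal U(t)^*\psi_t$ solves $i\partial_t\xi=\cL(t)\xi$, where
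\[
\cL(t)=\mathcal U(t)^*\Big(\lambda\hbar^2\sum_{i<j}V(x_i-x_j)-\mathbf 1_{\{t\leqslant t_*\}}\hbar^{-1}d\Gamma(\Phi_t-X_t)\Big)\mathcal U(t).
\]
This operator is bounded and self-adjoint on the $N$-body space.

Let $g=(1-\Delta)^4V$, and let $\tilde g$ be the kernel of $(1-\Delta)^{-4}$. Writing $g_z=g(\cdot-z)$, we have $V(x-y)=\int g_z(x)\tilde g_z(y)\,dz$. Set
\[
A_z(t)=U(t)^*g_zU(t),\qquad K_z(t)=QA_z(t)P\in\cK .
\]
A tilde denotes the same object built from $\tilde g$. Every estimate for $g$ below holds for $\tilde g$ with the same proof.

\subsection{Statement of The Main Theorems}

\begin{theorem}\label{thm:main}
Let $V$ be a real even Schwartz function and let $P$ be admissible. There are $\lambda_0,C,N_0>0$ such that for $|\lambda|\leqslant\lambda_0$ and $N\geqslant N_0$, the second order correction $\psi^{\mathrm{app}}_t$ of Theorem \ref{thm:corr} is defined and satisfies
\[
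\sup_{t\geqslant0}\big\|e^{-itH_N/\hbar}\Omega-\psi_t^{\mathrm{app}}\big\|\leqslant CN^{-1/31}.
\]
\end{theorem}

\begin{remark}
The interaction may have either sign. After time $t_*=N^{7/15}$, the state $\psi^{\mathrm{app}}_t$ evolves freely up to a phase, so the theorem also identifies the outgoing $N$-body scattering state. We do not treat large coupling or singular potentials, and we do not expect the exponent $1/31$ to be optimal.
\end{remark}

Theorem \ref{thm:main} follows from the next two theorems by taking $\lambda_0$ small. The first one constructs the correction and the second one bounds its error. For $k\in\cK\otimes\cK$ and $K\in\cK$, let $k\bar K\in\cK$ be the inner product of $K$ with the second factor of $k$.

\begin{theorem}\label{thm:corr}
Let a symmetric $k(t)\in\cK\otimes\cK$ solve
\begin{equation}\label{eq:k}
i\partial_tk=\lambda\hbar^2\int\big(K_z+k\overline{K_z}\big)\otimes\big(\tilde K_z+k\overline{\tilde K_z}\big)\,dz,\qquad k(0)=0,
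\end{equation}
on $[0,t_*]$, and put $k(t)=k(t_*)$ for $t>t_*$. Define
\[
T=\tfrac12c^*(k),\qquad \Psi=\sum_{j=0}^{L}\frac{T^j}{j!}\Omega,\qquad\hat\Psi=\frac{\Psi}{\|\Psi\|},\qquad \vartheta(t)=\int_0^t\la\hat\Psi,(i\partial_s-\cL)\hat\Psi\ra\,ds .
\]
Then $\psi_t^{\mathrm{app}}:=e^{i\vartheta(t)}\mathcal U(t)\hat\Psi(t)$ satisfies
\[
\|\psi_t-\psi_t^{\mathrm{app}}\|\leqslant\int_0^t\cE(s)\,ds,\qquad \cE:=\frac{\operatorname{dist}\big((i\partial_t-\cL)\Psi,\mathbb C\Psi\big)}{\|\Psi\|}.
\]
\end{theorem}

\begin{theorem}\label{thm:error}
Under the assumptions of Theorem \ref{thm:main}, equation \eqref{eq:k} has a unique solution on $[0,t_*]$, and
\[
\int_0^\infty\cE(t)\,dt\leqslant CN^{-1/30+C|\lambda|}(\log N)^C .
\]
\end{theorem}

Throughout, $C$ depends only on $V$ and on the bounds in Definition \ref{def:adm}. Theorem \ref{thm:error} rests on the long time behavior of the Hartree--Fock flow. Let
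\[
J_t=x-tp,\quad w_t=1+|J_t|^2+|p|^2,\quad n(t)=N\la t\ra^{-3},\quad\kappa(t)=\min\big(\la t\ra^{-1},\hbar^2n(t)\big).
\]
Define $M(t):\cK\to L^2(dz)$ by $(M(t)K)(z)=\hbar\la K_z(t),K\ra$.

\begin{theorem}\label{thm:HF}
For small $\lambda$, large $N$ and all $s,t\geqslant0$, the following hold.

(a) $\|w_tU(t)U(s)^*w_s^{-1}\|+\|w_tP_t\|\leqslant C$ and $\rho_t\leqslant Cn(t)$. Moreover,
\begin{equation}\label{eq:disp}
\|fU(t)w_0^{-1}\|_2\leqslant Cn(t)^{1/2}\|f\|_2\qquad\text{for }f\in L^2(\R^3).
\end{equation}

(b) $\|M(t)\|^2\leqslant C\kappa(t)$. There is also a finite family of mutually orthogonal projections $\Pi_j$ on $\cK$, $j\geqslant0$, independent of $t$ and with sum $1$, such that
\begin{equation}\label{eq:smooth}
\|M(t)\Pi_j\|\leqslant C\la t\ra^{-1/2}2^{-|j-l|/2}\qquad\text{when }2^l\leqslant\la t\ra<2^{l+1}.
\end{equation}

(c) $\hbar^2\int\|K_z(t)\|_2^2\,dz\leqslant C\min(\la t\ra,\hbar^{-1})$.
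\end{theorem}

\subsection{Comparison with Results in \cite{BPS,BNPSS,Chen,NRS}}\label{sec:comparison}

The bound of \cite{BPS} on the one-particle density matrix is of order $\exp(c_1\exp(c_2t))$. The norm approximation of \cite{BNPSS} is built around a stationary, translation invariant Fermi sea, and its error also grows with $t$. Neither result needs small coupling, so Theorem \ref{thm:main} does not contain them. What it adds is a norm approximation around a moving, inhomogeneous Fermi sea which is valid for all time.

Two features of the Bosonic proofs \cite{Chen,NRS} are missing here. First, the coefficients of the equation for the Bosonic kernel are integrable in time. In our case $\int\kappa\,dt$ is of order $\log N$. We replace integrability by \eqref{eq:smooth}, a smoothing estimate of Kato type \cite{Kato}. It says that different dyadic time intervals excite almost orthogonal parts of $\cK$.

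Second, the Bosonic kernel stays bounded in $L^2$. Our bound for $\|k\|_2$ grows to about $N^{1/6}$. A formal count of the collisions near $t=N^{1/3}$ suggests that this order is attained, although we neither prove nor use this. The state $\Psi$ may thus carry about $N^{1/3}$ excitations, and estimating the errors by powers of the number operator loses too much. Lemma \ref{lem:key} bounds their variances instead.

Several ingredients come from elsewhere. The exponential ansatz is that of coupled cluster theory \cite{CK}. It is known that keeping only its ring diagrams gives the random phase approximation \cite{SHS}. Density decay uniform in $\hbar$, for the Hartree equation, was obtained by Hadama and Hong \cite{HH} and Hadama \cite{Had}, and we use the vector field $J_t$ as in \cite{HH}. At $t=0$, part (c) of Theorem \ref{thm:HF} is a commutator bound of the kind proved in \cite{FM,Laf}.

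\subsection{Outline of The Paper}

Section \ref{sec:derive} derives equation \eqref{eq:k} and proves Theorem \ref{thm:corr}. Theorem \ref{thm:error} is proved in Sections \ref{sec:k} and \ref{sec:error}, which treat the kernel and the error terms respectively. Theorem \ref{thm:HF} concerns only the one-particle flow, and its proof is deferred to Section \ref{sec:HF}.

\section{The Derivation of 2nd Order Corrections / Proof of Theorem \ref{thm:corr}}\label{sec:derive}

\subsection{The Generator}

Let colons denote normal ordering in $c,c^*$. By Wick's theorem, the contractions of the interaction produce a scalar and the operator $\hbar^{-1}d\Gamma(\Phi_t-X_t)$. Hence, up to a scalar,
\begin{gather*}
\cL=\cL_4+\mathbf 1_{\{t>t_*\}}\cL_2,\\
\cL_4=\frac{\lambda\hbar^2}{2}\int:d\Gamma(A_z)\,d\Gamma(\tilde A_z):dz,\qquad
\cL_2=\hbar^{-1}:d\Gamma\big(U^*(\Phi_t-X_t)U\big):.
\end{gather*}
Split $A_z$ and $\tilde A_z$ into four blocks each, which we call vertices.
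\begin{itemize}
\item The \emph{pair vertices} $QA_zP$ and $PA_zQ$ give $c^*(K_z)$ and $c(K_z)$.
\item The \emph{diagonal vertices} $QA_zQ$ and $PA_zP$ have one annihilation leg and one creation leg.
\end{itemize}
Operators act on hole legs through their complex conjugates. This changes no norm, and we will not indicate it.

\subsection{Equation for $k$}

Write $\Psi_j=\sum_{i\leqslant j}T^i\Omega/i!$, so that $\Psi=\Psi_L$. Each $c_i$ is a graded derivation of the exterior algebra. Therefore every normal ordered monomial $\mathcal A$ satisfies
\begin{equation}\label{eq:diagrams}
\mathcal A\,\Psi_L=\sum_{\text{diagrams}}c^*(r)\,\Psi_{L-d}.
\end{equation}
A diagram divides the annihilation legs of $\mathcal A$ into $d$ groups of at most four legs. It contracts each group with equally many legs of a separate copy of $k$. The tensor $r$ is the result, up to a numerical coefficient. The number of diagrams and their coefficients are bounded in terms of the degree of $\mathcal A$.

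Number the legs of $k$ from $1$ to $4$, so that $12$ and $34$ are its two particle-hole pairs. Call a diagram of $\cL_4$ a \emph{ring} if both vertices are pair vertices, and every group consists of the two legs of one vertex, contracted with the legs $12$ or the legs $34$. Such a contraction turns $c(K_z)$ into $c^*(k\overline{K_z})$. So the rings add up to
\[
\frac{\lambda\hbar^2}{2}\int c^*\big(K_z+k\overline{K_z}\big)\,c^*\big(\tilde K_z+k\overline{\tilde K_z}\big)\,dz .
\]
On the other hand, $\partial_t\Psi=\dot T\Psi_{L-1}$. Equation \eqref{eq:k} says exactly that the sum of the rings is $i\dot T$. Its right side is unchanged when $g$ and $\tilde g$ are swapped, because $V$ is even. Hence it preserves the symmetry of $k$.

\subsection{The Proof of Theorem \ref{thm:corr}}

The phase $\vartheta$ is real because $\|\hat\Psi\|=1$. By its definition, $(i\partial_t-\cL)(e^{i\vartheta}\hat\Psi)$ is the component of $e^{i\vartheta}(i\partial_t-\cL)\Psi/\|\Psi\|$ orthogonal to $\Psi$. Its norm is $\cE$. Since $\cL$ is self-adjoint and $\xi_0=\hat\Psi(0)=\Omega$, Duhamel's formula gives the theorem. \qed

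\section{Solving Equation \eqref{eq:k} / Proof of Theorem \ref{thm:error} (Part I)}\label{sec:k}

We write $a\lessapprox b$ for $a\leqslant C\hbar^{-C|\lambda|}|\log\hbar|^Cb$. Set
\[
v=\hbar\kappa^{1/2},\qquad\sigma=\big(\kappa\min(\la t\ra,\hbar^{-1})\big)^{1/2},\qquad\tau=\min(\la t\ra,\hbar^{-1/2}).
\]
Splitting the time axis at $\hbar^{-1/2}$ and $\hbar^{-1}$, we find
\begin{equation}\label{eq:int}
\int_0^\infty\kappa\leqslant C|\log\hbar|,\qquad\int_0^t\sigma\lessapprox\tau(t),\qquad\int_0^tv\leqslant C\hbar\,\tau(t)^{1/2}.
\end{equation}

\subsection{Norms of Tensors}

A \emph{cut} $I|J$ of a tensor $a$ is a division of its legs into two sets. We let $\|a\|_{I|J}$ be the operator norm of $a$, viewed as a matrix with row indices $I$ and column indices $J$. If one set is empty, this is $\|a\|_2$.

Suppose that $a$ and $a'$ are contracted along a set $E$ of legs, and that their remaining legs are divided into $I,J$ and $I',J'$ respectively. Applying first $a'$ and then $a$ gives
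\begin{equation}\label{eq:rule}
\|a\circ a'\|_{II'|JJ'}\leqslant\|a\|_{I|JE}\,\|a'\|_{I'E|J'} .
\end{equation}
In particular, to bound $\|r\|_2$ for a diagram, we may measure any one of its tensors in $\|\cdot\|_2$. Each other tensor is then measured in the cut which isolates the legs leading to the chosen one.

A tensor with four legs has the \emph{direct} cut $12|34$, two \emph{crossed} cuts, and four \emph{single} cuts which isolate one leg. We let $\|a\|_\times$ be the maximum over the crossed and single cuts.

We will often use the factorization
\begin{equation}\label{eq:factor}
g=ff',\qquad f=\la x\ra^{-2},\qquad f'=\la x\ra^2g,\qquad f,f'\in H^2\cap L^\infty.
\end{equation}
Note that $\int f_z^2\,dz$ is a constant, and likewise for $f'$ and $g$. With \eqref{eq:disp}, this gives $\int\|w_0^{-1}A_z\phi\|_2^2\,dz\leqslant Cn\|\phi\|_2^2$. Since $\|w_0P\|\leqslant C$, we obtain
\begin{equation}\label{eq:row}
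\Big\|\int A_zw_0^{-2}A_z\,dz\Big\|\leqslant Cn,\qquad\Big\|\int K_zK_z^*\,dz\Big\|\leqslant C\min(1,n).
\end{equation}

\begin{lemma}\label{lem:vertex}
Let $G_z$ and $\tilde G_z$ be vertices, and let $\cV=\hbar^2\int G_z\otimes\tilde G_z\,dz$.

(i) The crossed cuts of $\cV$ are at most $C\hbar^2$.

(ii) If $\tilde G_z$ is a pair vertex, then the crossed cuts and the single cuts which isolate a leg of $G_z$ are at most $Cv$.

(iii) If both are pair vertices, then $\|\cV\|_{12|34}\leqslant C\kappa$, $\|\cV\|_2\leqslant C\sigma$ and $\|\cV\|_\times\leqslant Cv$.
\end{lemma}

\begin{proof}
The operators $\int G_z^*G_z\,dz$ and $\int G_zG_z^*\,dz$ are bounded by $\|g\|_2^2$. A crossed cut is the norm of $\cV$ as a two-particle operator, possibly with one factor transposed. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
\Big\|\int G_z\otimes\tilde G_z\,dz\Big\|^2\leqslant\Big\|\int G_zG_z^*\,dz\Big\|\,\Big\|\int\tilde G_z^*\tilde G_z\,dz\Big\|,
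\end{equation}
and the same holds with $G$ and $\tilde G$ exchanged. This proves (i).

In case (ii), one of these two inequalities contains $\int\tilde K_z\tilde K_z^*\,dz$ or its complex conjugate. So the crossed cuts are at most $C\hbar^2\min(1,n)^{1/2}\leqslant Cv$. For a single cut, Theorem \ref{thm:HF}(b) gives
\[
\Big\|\hbar^2\int G_z^*\phi\otimes\tilde G_z\,dz\Big\|_2\leqslant\hbar\|\tilde M\|\Big(\int\|G_z^*\phi\|_2^2\,dz\Big)^{1/2}\leqslant Cv\|\phi\|_2 ,
\]
and the other leg of $G_z$ is treated in the same way. In case (iii), $\cV$ equals $M^*(\tilde M^*)^T$ up to conjugations, and we apply Theorem \ref{thm:HF}(b) and (c).
\end{proof}

\subsection{Apriori Estimates and The Existence of $k$}

A superscript $(i)$ means that an operator acts on leg $i$. Let
\[
e(t)=\hbar\tau^{1/2}+\hbar\big(\hbar\min(t,t_*)\big)^{3/2}.
\]

\begin{proposition}\label{prop:k}
For small $\lambda$, equation \eqref{eq:k} has a unique solution on $[0,t_*]$. For all $t\geqslant0$ and every leg $i$,
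\begin{gather*}
\|k\|_{12|34}\leqslant C|\lambda|,\qquad\|k\|_2\lessapprox\tau,\qquad\|k\|_\times\lessapprox\hbar\tau^{1/2},\\
\|w_0^{(i)}k\|_{i|\mathrm{rest}}+N^{-1/2}\|w_0^{(i)}k\|_2\lessapprox e .
\end{gather*}
\end{proposition}

\begin{proof}
Regard $k$ as a matrix, in a basis of $\cK$ in which the $\Pi_j$ are diagonal. With $Y=M^*+k\overline{M^*}$, the equation reads $i\dot k=\lambda Y\tilde Y^T$. This is an ODE in the Hilbert--Schmidt class with continuous coefficients, so it has a unique local solution.

\emph{Step I: The direct cut.} Assume that $\|\Pi_ik\Pi_j\|\leqslant\la i-j\ra^{-2}$ for all $i,j$, up to some time. We use
\[
\sum_l\la i-l\ra^{-2}\la l-j\ra^{-2}\leqslant C\la i-j\ra^{-2}.
\]
Together with \eqref{eq:smooth}, it gives $\|\Pi_iY(t)\|\leqslant C\la t\ra^{-1/2}\la i-l\ra^{-2}$ for $2^l\leqslant\la t\ra<2^{l+1}$. The integral of $\la t\ra^{-1}$ over each such interval is bounded. Integrating the equation, we get $\|\Pi_ik\Pi_j\|\leqslant C|\lambda|\la i-j\ra^{-2}$. For small $\lambda$ this closes the bootstrap, and Schur's test gives $\|k\|_{12|34}\leqslant C|\lambda|$.

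\emph{Step II: Single cuts and Hilbert--Schmidt norms.} Expand the equation as
\begin{equation}\label{eq:q}
i\dot k=q+q'k+k(q''+q'''k).
\end{equation}
The four coefficients are of the form $\lambda\cV$, with $\cV$ as in Lemma \ref{lem:vertex}(iii). The first vertex of $q$ and $q'$ is $K_z$. By Duhamel's formula,
\[
k(t)=-i\int_0^t(q+q'k)(s)\,\mathcal W(s,t)\,ds,\qquad\|\mathcal W(s,t)\|\leqslant e^{C|\lambda|\int\kappa}\lessapprox1 .
\]
Consequently, any norm with the property $\|aa'\|_\sharp\leqslant\|a\|_\sharp\|a'\|_{12|34}$ satisfies
\begin{equation}\label{eq:ideal}
\|k(t)\|_\sharp\lessapprox\int_0^t\big(\|q\|_\sharp+\|q'\|_\sharp\big)\,ds .
\end{equation}
By \eqref{eq:rule}, the norms $\|\cdot\|_2$, $\|\cdot\|_{1|234}$ and $\|\cdot\|_{2|134}$ have this property. Lemma \ref{lem:vertex} and \eqref{eq:int} now bound $\|k\|_2$ and these two single cuts. The other single cuts follow by symmetry. In particular, the solution exists up to $t_*$.

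\emph{Step III: Crossed cuts.} By \eqref{eq:rule}, a crossed cut of a matrix product is at most the product of two single cuts. So the crossed cuts of the right side of \eqref{eq:q} are $\lessapprox v+\kappa\hbar^2\tau$. We integrate this using \eqref{eq:int}.

\emph{Step IV: Weights.} On a hole leg, $w_0$ is bounded and the space has dimension $N$, so Step II suffices. By symmetry it remains to treat leg $1$. The operator $B=w_0QU^*w_t^{-1}$ is bounded by Theorem \ref{thm:HF}(a). Commuting $w_t$ through $g_z$, we get
\[
w_0K_z=B\,w_tg_zUP=\sum_{|\alpha|\leqslant2}B\,(\partial^\alpha g)_z\,B_\alpha .
\]
The $B_\alpha$ do not depend on $z$, have rank at most $N$, and satisfy $\|B_\alpha\|\leqslant C\la\hbar t\ra^2$. The single cut estimate in the proof of Lemma \ref{lem:vertex} therefore gives
\[
\|w_0^{(1)}q\|_{1|234}+N^{-1/2}\|w_0^{(1)}q\|_2\leqslant Cv\la\hbar t\ra^2,
\]
and likewise for $q'$. Since $\int_0^{\min(t,t_*)}v\la\hbar s\ra^2ds\leqslant Ce(t)$, we conclude by \eqref{eq:ideal}.
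\end{proof}

The weighted bound shows that the excitations disperse. Put $\ell=n^{1/2}e$. For a diagonal vertex $G_z$ and $\phi\in L^2(dz)$, we apply \eqref{eq:disp} to the function $\phi*g$ and obtain
\begin{equation}\label{eq:local}
\Big\|\int\phi(z)\,G_z^{(i)}k\,dz\Big\|_2\lessapprox\ell\,\|\phi\|_2 .
\end{equation}
Direct computation, with $e(t_*)\leqslant C\hbar^{2/5}$, gives
\begin{equation}\label{eq:ell}
\tau\ell\leqslant C\hbar^{-1/2},\qquad\int_0^\infty\ell\lessapprox\hbar^{-1/2},\qquad\int_{t_*}^\infty\ell\leqslant C\hbar^{-2/5}.
\end{equation}

\section{Error Estimates / Proof of Theorem \ref{thm:error} (Part II)}\label{sec:error}

By \eqref{eq:diagrams}, every error term is a creation operator applied to a truncation of $\Psi$. Multiples of $\Psi$ do not contribute to $\cE$. So the relevant quantity is
\[
\sd(\mathcal A)=\min_{\chi\in\mathbb C}\frac{\|(\mathcal A-\chi)\Psi\|}{\|\Psi\|}.
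\]

\begin{lemma}[Key Lemma]\label{lem:key}
There is an absolute constant $\delta_0>0$ with the following property. Let $N$ be large, and suppose that
\[
\|k\|_{12|34}\leqslant\delta_0,\qquad\|k\|_\times\leqslant\epsilon\leqslant N^{-6/25},\qquad\|k\|_2\leqslant\beta,\qquad1\leqslant\beta\leqslant N^{9/50}.
\]
Then every tensor $r$ of degree $m$ satisfies:

(a) $\|c^*(r)\Psi\|+\|c(r)\Psi\|\leqslant C\beta^{\lfloor m/4\rfloor}\|r\|_2\|\Psi\|$, for $m\leqslant220$.

(b) $\|c^*(r)(\Psi-\Psi_{L-d})\|\leqslant CN^{-1}\|r\|_2\|\Psi\|$, for $m\leqslant12$ and $d\leqslant4$.

(c) $\sd(c^*(r))+\sd(c(r))\leqslant C\beta^{m/4-1}\|r\|_2$, for $m=4,8$.

(d) $\|c^*(r)\Psi\|\leqslant C\|r\|_\bullet\|\Psi\|$, for $m=6$, where
\[
\|r\|_\bullet=\|r\|_2+\beta\max_{|I|=2}\|r\|_{I|\mathrm{rest}} .
\]
\end{lemma}

\begin{proof}
Divide all the $\Psi_j$ by $\|\Psi\|$. Antisymmetrization preserves $c^*(r)$ and does not increase $\|r\|_2$ or $\|r\|_\bullet$. For antisymmetric $r$, let $r_I$ be the tensor obtained by fixing the first $j$ indices to be $I$. Wick's theorem gives
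\begin{equation}\label{eq:wick}
c(r)c^*(r)=\sum_{j=0}^m(-1)^{m-j}j!\binom mj^2\sum_{|I|=j}c^*(r_I)c(r_I),
\end{equation}
and $\sum_{|I|=j}\|r_I\|_2^2=\|r\|_2^2$.

\emph{Step 0: A crude bound.} Let $b_m$ be the best constant in $\|c^*(r)\xi\|\leqslant b_m\|r\|_2\|\xi\|$ for vectors $\xi$ with at most $4L$ excitations. By taking adjoints, $b_m$ also bounds $c(r)$ on these vectors. We claim that
\begin{equation}\label{eq:bell}
b_m\leqslant C_mL^{m/4}.
\end{equation}
This is the bound of Yang and Bell \cite{Yang,Bell}; the following anticommutator argument is similar to the one in \cite{Chr}. For odd $m$, the term $j=0$ of \eqref{eq:wick} is negative, so $b_m\leqslant C_m\max_{j<m}b_j$. For even $m$, we write $c^*(r)=\sum_ic_i^*c^*(r_i)$, and Cauchy--Schwarz gives $b_m\leqslant(4L+m)^{1/2}b_{m-1}$. This proves \eqref{eq:bell}.

\emph{Step 1: Proof of (a).} Let $\mu_m$ and $\alpha_m$ be the suprema of $\|c^*(r)\Psi\|$ and $\|c(r)\Psi\|$ over $\|r\|_2=1$. By \eqref{eq:wick}, $\mu_m\leqslant C_m\max_{j\leqslant m}\alpha_j$.

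Expand $c(r)\Psi$ by \eqref{eq:diagrams}, and put $\delta=\max(\delta_0,\epsilon)$. A diagram having $s_i$ groups of size $i$ produces a tensor $r'$ of degree $m'$, with
\[
m'=m+2s_1-2s_3-4s_4,\qquad\|r'\|_2\leqslant C_m\epsilon^{s_1+s_3}\delta^{s_2}\beta^{s_4}\|r\|_2 .
\]
Different numbers of excitations are orthogonal, so $\|c^*(r')\Psi_{L-d}\|\leqslant\|c^*(r')\Psi\|$. Thus
\begin{equation}\label{eq:hier}
\alpha_m\leqslant C_m\sum\epsilon^{s_1+s_3}\delta^{s_2}\beta^{s_4}\mu_{m'} .
\end{equation}
Let $\eta=\epsilon L^{1/2}\leqslant N^{-1/25}$, and consider the statement
\[
(H_i)\qquad\alpha_m+\mu_m\leqslant C\big(\beta^{\lfloor m/4\rfloor}+\eta^iL^{m/4}\big).
\]
By \eqref{eq:bell}, $(H_0)$ holds. Assume $(H_i)$ for $m\leqslant3m_0$. We prove $(H_{i+1})$ for $m\leqslant m_0$ by induction on $m$, starting from $\alpha_0=\mu_0=1$. There are three kinds of terms in \eqref{eq:hier}.
\begin{itemize}
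\item If $s_1\geqslant1$, we use $(H_i)$, which applies because $m'\leqslant3m$. Since $\lfloor m'/4\rfloor\leqslant\lfloor m/4\rfloor+s_1-s_4$ and $\beta\leqslant L$, the term is at most $C(\epsilon\beta)^{s_1}\beta^{\lfloor m/4\rfloor}+C\eta^{i+s_1}L^{m/4}$. Here $\epsilon\beta\leqslant1$.
\item If $s_1=0$ and $s_3+s_4\geqslant1$, then $m'<m$ and $m'\leqslant m-4s_4$. The induction on $m$ applies.
\item If all groups have size two, the term is at most $C_m\delta\mu_m$. It is absorbed when $\delta$ is small in terms of $m_0$.
\end{itemize}
This proves $(H_{i+1})$. After a fixed number of iterations we have $\eta^iL^{55}\leqslant1$, which gives (a). Only a fixed range of degrees has been used, so $\delta_0$ is absolute.

\emph{Step 2: Proof of (b).} We have
\[
T^j\Psi_{L-j}=\sum_{i\leqslant L}i(i-1)\cdots(i-j+1)\frac{T^i\Omega}{i!}.
\]
Taking $j=55$ and using (a), we get $\|\Psi-\Psi_{L-d}\|\leqslant C(\beta^2/L)^{55}\leqslant CN^{-11/5}$. Now apply \eqref{eq:bell}, with $L^3\leqslant N^{6/5}$.

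\emph{Step 3: Proof of (c).} Let $\nu_m$ be the supremum of $\sd(c^*(r))$ over $\|r\|_2=1$, so that $\nu_0=0$. For any operator $\mathcal A$,
\[
\sd(\mathcal A)^2=\sd(\mathcal A^*)^2+\la\Psi,[\mathcal A^*,\mathcal A]\Psi\ra .
\]
For even $m$, the commutator $[c(r),c^*(r)]$ consists of the terms $j\geqslant1$ of \eqref{eq:wick}. So for $m=4,8$ and $\|r\|_2=1$, part (a) gives
\[
\sd(c^*(r))\leqslant\sd(c(r))+C\beta^{m/4-1}.
\]
In the expansion of $c(r)\Psi$, the number $s=s_1+s_3$ is even. If $s\geqslant2$, then by (a) the term is at most
\[
C\epsilon^s\beta^{m/4+s/2}\leqslant C(\epsilon\beta)^s\beta^{m/4-1}.
\]
If $s=0$, we replace $\Psi_{L-d}$ by $\Psi$, at a cost $CN^{-1}\beta^2\leqslant C$ by (b). The term then contributes at most $C\delta^{s_2}\beta^{s_4}\nu_{m-4s_4}$. Hence
\[
\sd(c(r))\leqslant C\delta\nu_m+C\beta^{m/4-1}+C\sum_{1\leqslant s_4\leqslant m/4}\beta^{s_4}\nu_{m-4s_4}.
\]
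Absorbing the first term proves (c) for $m=4$, and then for $m=8$.

\emph{Step 4: Proof of (d).} Let $\mu^\bullet<\infty$ be the best constant in (d). Drop the negative terms of \eqref{eq:wick}, and use (a) in degrees $0$ and $2$. This gives
\[
\|c^*(r)\Psi\|^2\leqslant\|c(r)\Psi\|^2+C\sum_{|I|=2}\|c(r_I)\Psi\|^2+C\|r\|_2^2 .
\]
We can write $\la\Psi,c(r_I)\Psi\ra=\la r_I,\zeta\ra$, for a tensor $\zeta$ with $\|\zeta\|_2\leqslant\alpha_4\leqslant C\beta$. By (c), the middle sum is at most
\[
C\|r\|_2^2+\sum_{|I|=2}|\la r_I,\zeta\ra|^2\leqslant C\|r\|_\bullet^2 .
\]
It remains to expand $c(r)\Psi$.
\begin{itemize}
\item For $s=2,4,6$, the term is at most $C\epsilon^s\beta^{\lfloor(6+2s)/4\rfloor}\|r\|_2\leqslant C\|r\|_2$.
\item For $s=0$ and $s_4=1$, the tensor $r'$ has degree $2$, and $\|r'\|_2\leqslant C\|r\|_\bullet$.
\item For $s_2=3$, we have $\|r'\|_2\leqslant C\delta^3\|r\|_2$. If $I$ consists of the two free legs of one copy of $k$, then $\|r'\|_{I|\mathrm{rest}}\leqslant C\delta^3\max_{|I'|=2}\|r\|_{I'|\mathrm{rest}}$. Otherwise $I$ takes one leg from each of two copies. Measuring these two copies in single cuts, we get $\|r'\|_{I|\mathrm{rest}}\leqslant C\epsilon^2\delta\|r\|_2$. So $\|r'\|_\bullet\leqslant C\delta\|r\|_\bullet$.
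\end{itemize}
Thus $\mu^\bullet\leqslant C+C\delta\mu^\bullet$, and (d) follows.
\end{proof}

By Proposition \ref{prop:k}, the Key Lemma applies for small $\lambda$ and large $N$, with
\[
\beta(t)\lessapprox\tau(t)\leqslant\hbar^{-1/2},\qquad\epsilon(t)\lessapprox\hbar^{3/4}.
\]
Call $\sd(c^*(r))$ the \emph{size} of a diagram. By (a) and (c), in degrees $2,4,6,8,10,12$ the size is at most $C\|r\|_2$ times
\begin{equation}\label{eq:loss}
1,\quad1,\quad\beta,\quad\beta,\quad\beta^2,\quad\beta^3
\end{equation}
respectively. Diagrams of degree $0$ have size $0$. We now go through all the diagrams which are not rings, using \eqref{eq:rule}, Lemma \ref{lem:vertex} and $\epsilon\beta\leqslant1$.

\subsection{Error Terms with Two Pair Vertices}

Here $\|\cV\|_2\leqslant C\sigma$. The diagram of degree $0$ has $\|r\|_2\leqslant C\sigma\beta$.

Suppose that some group has odd size. Then at least two groups do. In degrees $4$ and $8$ we get $\|r\|_2\leqslant C\sigma\epsilon^2$, and in degree $12$ we get $\|r\|_2\leqslant C\sigma\epsilon^4$.

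Suppose that all groups have size two, so that the degree is $4$. Since the diagram is not a ring, one of two things happens. Either some copy of $k$ is used in a crossed cut, and then $\|r\|_2\leqslant C\sigma\epsilon$. Or some group contains a leg of each vertex. We then measure its copy of $k$ in $\|\cdot\|_2$ and $\cV$ in a crossed cut, and obtain $\|r\|_2\leqslant C\beta v$.

By \eqref{eq:loss}, all these diagrams have size at most $C(\sigma\epsilon+\beta v)$.

\subsection{Error Terms with One Diagonal Vertex}

Let $i$ and $o$ be the annihilation and creation legs of the diagonal vertex. Let $k_0$ be the copy of $k$ attached to $i$. Whatever the group of $i$ is, the cut of $\cV$ which isolates it is covered by Lemma \ref{lem:vertex}(ii). Measuring $k_0$ in $\|\cdot\|_2$, we get
\[
\|r\|_2\leqslant C\beta v\,\epsilon^{s},
\]
where $s$ is the number of other copies which are attached by a single leg. The possible values of (degree, $s$) are $(2,0)$, $(6,1)$, $(10,2)$ and $(6,0)$. The first three have size at most $C\beta v$.

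The case $(6,0)$ needs part (d) of the Key Lemma. In this case $r$ is the contraction of $k_0$ along $i$ with a tensor $\cV'$ having legs $a,b,o,i$. If the pair vertex creates, then $\cV'=\cV$. If it annihilates, $\cV'$ is $\cV$ with one copy of $k$ attached to both legs of the pair vertex, and $a,b$ are the free legs of that copy. In both cases, \eqref{eq:rule} shows that the crossed cuts of $\cV'$, and the single cuts isolating $o$ or $i$, are at most $Cv$.

Let $I$ be a set of two legs of $r$, and let $y$ denote any free leg of $k_0$. By \eqref{eq:rule}, $\|r\|_{I|\mathrm{rest}}$ is bounded as follows, with $b$ treated like $a$:
\[
\begin{array}{ll}
I\text{ consists of two legs of }k_0:&\|k_0\|_{I|\mathrm{rest}}\,\|\cV'\|_{i|abo}\leqslant Cv,\\
I=\{a,y\}:&\|k_0\|_{y|\mathrm{rest}}\,\|\cV'\|_{ai|bo}\leqslant Cv,\\
I=\{o,y\}:&\|\cV'\|_{o|abi}\,\|k_0\|_{yi|\mathrm{rest}}\leqslant Cv,\\
I=\{a,o\}:&\|\cV'\|_{ao|bi}\,\|k_0\|_{i|\mathrm{rest}}\leqslant Cv .
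\end{array}
\]
For $I=\{a,b\}$, we use Theorem \ref{thm:HF}(b) on the pair vertex and \eqref{eq:local} on the diagonal one. This gives $\|r\|_{I|\mathrm{rest}}\lessapprox v\ell$. So the size is $\lessapprox\beta v(1+\ell)$.

\subsection{Error Terms with Two Diagonal Vertices}

Suppose that the two annihilation legs go to different copies of $k$. Then $r$ is a multiple of $\hbar^2\int G_zk\otimes\tilde G_zk\,dz$ and has degree $8$. We use \eqref{eq:local} for one factor and $\int\|\tilde G_zk\|_2^2\,dz\leqslant C\beta^2$ for the other. This gives $\|r\|_2\lessapprox\hbar^2\ell\beta$, so the size is $\lessapprox\hbar^2\ell\beta^2$.

Suppose that they go to the same copy. The degree is $4$, and Lemma \ref{lem:vertex}(i) gives $\|r\|_2\leqslant C\hbar^2\beta$. Alternatively, insert $w_0^{-1}w_0$ on one of the contracted legs. By \eqref{eq:CS} and \eqref{eq:row}, $\|r\|_2\leqslant C\hbar^2n^{1/2}\|w_0^{(i)}k\|_2$. So by Proposition \ref{prop:k}, the size is
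\[
\lessapprox\hbar^2\min\big(\beta,N^{1/2}\ell\big).
\]

\subsection{Error Terms for $t>t_*$}

After time $t_*$, the rings are no longer cancelled, and $\cL_2$ is present. The rings which contain $k$ have degree $4$ and $\|r\|_2\leqslant C\kappa\beta\leqslant C\beta v$.

For the ring $c^*(q)$, we use the Pauli principle and antisymmetrize $q$ in its two hole legs. The result $q^a$ satisfies
\[
\|q^a\|_2^2\leqslant C\hbar^4\iint V(x-y)^2\big(\rho_t(x)\rho_t(y)-|P_t(x,y)|^2\big)\,dx\,dy .
\]
Let $u(x)\in\mathbb C^N$ be the vector of the orbitals of $P_t$, multiplied by $e^{-i|x|^2/2\hbar t}$. The bracket equals
\[
|u(x)|^2|u(y)|^2-|\la u(x),u(y)\ra|^2\leqslant|u(x)|^2|u(x)-u(y)|^2 .
\]
By Theorem \ref{thm:HF}(a), $|u|^2\leqslant Cn$ and $\|\nabla u\|_2=(\hbar t)^{-1}\|J_tP_t\|_2\leqslant CN^{1/2}(\hbar t)^{-1}$. Hence this ring has size at most
\[
C\hbar^2(nN)^{1/2}(\hbar t)^{-1}\leqslant C\hbar^{-2}t^{-5/2}.
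\]

Finally, $\hbar^{-1}\|\Phi_t-X_t\|\leqslant C\hbar^2n$, and the off-diagonal blocks of this operator have rank at most $N$. So the diagrams of $\cL_2$ of degrees $2$, $4$ and $6$ have $\|r\|_2$ at most $C\hbar^2n$ times $N^{1/2}$, $\beta$ and $N^{1/2}\epsilon^2$ respectively. Their size is at most $C\hbar^2nN^{1/2}$.

\subsection{Integration in Time}

By \eqref{eq:int} and \eqref{eq:ell},
\begin{align*}
\int_0^\infty\big(\sigma\epsilon+\beta v(1+\ell)\big)\,dt&\lessapprox\hbar^{1/4},\\
\int_0^\infty\hbar^2\ell\beta^2\,dt&\lessapprox\hbar^{1/2},\\
\int_0^{t_*}\hbar^2\beta\,dt+\int_{t_*}^\infty\hbar^2N^{1/2}\ell\,dt&\lessapprox\hbar^{1/10},\\
\int_{t_*}^\infty\big(\hbar^{-2}t^{-5/2}+\hbar^2nN^{1/2}\big)\,dt&\leqslant C\hbar^{1/10}.
\end{align*}
We must still replace $\Psi_{L-d}$ by $\Psi$, in \eqref{eq:diagrams} and in $\partial_t\Psi$. By part (b) of the Key Lemma, this costs $CN^{-1}\|r\|_2$ for each tensor $r$ involved. Besides those bounded above, these are the rings and $\dot k$, with $\|r\|_2\leqslant C\sigma$, and the scalar diagram. Their total cost is at most $CN^{-1}\int\sigma\beta\,dt\lessapprox\hbar^2$.

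On $[0,t_*]$ the rings cancel $i\dot T$ by \eqref{eq:k}. Therefore $\int_0^\infty\cE\,dt\lessapprox\hbar^{1/10}$, which is Theorem \ref{thm:error}. \qed

\section{The Long Time Behavior of The Hartree--Fock Equation / Proof of Theorem \ref{thm:HF}}\label{sec:HF}

Write $Z=(x,p)$, and let $\partial_j=\frac i\hbar[Z_j,\cdot]$ act on operators. Set $\|B\|_{H^1}=\|B\|_2+\|\partial B\|_2$.

We call the Weyl quantizations of a bounded subset of $\mathcal S(\R^6)$ \emph{Schwartz operators}. We use the following standard facts \cite[Chapter 7]{DS}. The class is stable under products and under the $\partial_j$. Commutators of its elements are $O(\hbar)$. Each element $S'$ satisfies $\|w_0S'\|\leqslant C$ and $\|S'\|_2^2\leqslant CN$, and can be written as $\int\hat s(\xi)e^{i\xi\cdot Z}d\xi$ with $\hat s$ bounded in $\mathcal S$.

Since $\|S^{-1}P\|\leqslant1$, we have $\|w_0P\|\leqslant C$.

\subsection{Decay of The Density}

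The operator $w_t$ is the free evolution of $w_0$. By the usual estimates for the harmonic oscillator, $\|w_t\phi\|_2$ is equivalent to the sum of the norms of all words of length at most two in $J_t,p$ applied to $\phi$. Since $J_t$ is conjugate to $-tp$ by a multiplication operator, computing with kernels gives
\begin{equation}\label{eq:free}
\|fw_t^{-1}\|_2\leqslant Cn(t)^{1/2}\|f\|_2 .
\end{equation}

At fixed $N$, the quantity $\|w_tP_t\|$ is finite and continuous in $t$. Suppose that it is at most $D\geqslant1$ on an initial subinterval of $[0,t_*]$. Then \eqref{eq:free} gives $\rho_t\leqslant CD^2n(t)$, and so
\begin{equation}\label{eq:Phi}
\|\partial^\alpha\Phi_t\|_\infty\leqslant C_\alpha|\lambda|D^2\la t\ra^{-3}.
\end{equation}
Since $[J_t,\Phi]=i\hbar t\nabla\Phi$, it follows that
\[
\hbar^{-1}\|[w_t,\Phi_t]w_t^{-1}\|\leqslant C|\lambda|D^2\big(\la t\ra^{-2}+\hbar\la t\ra^{-1}\big).
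\]

For the exchange term, let $V\odot B$ have kernel $V(x-y)B(x,y)$. Then $\|V\odot B\|\leqslant C\|\hat V\|_{L^1}\|B\|$, and Schur's test gives $\|V\odot P_t\|\leqslant\|V\|_{L^1}\sup\rho_t$. Also
\[
J_t(V\odot B)=V\odot J_tB+i\hbar t\,(\nabla V)\odot B,
\]
and similarly for $p$. In $w_tX_t$, the terms with at most one derivative on $V$ are handled by the first bound. Those with two derivatives are handled by both bounds, using $(\hbar\la t\ra)^2\min(1,n)\leqslant1$. We obtain
\begin{equation}\label{eq:X}
\hbar^{-1}\|w_tX_t\|\leqslant C|\lambda|D^2\hbar^2\la\hbar t\ra .
\end{equation}

Thus any $\phi_t=U(t)\phi$ satisfies
\[
\Big|\frac{d}{dt}\|w_t\phi_t\|_2\Big|\leqslant C|\lambda|D^2\big(\la t\ra^{-2}+\hbar\la t\ra^{-1}+\hbar^2\la\hbar t\ra\big)\|w_t\phi_t\|_2 .
\]
The bracket has a bounded integral over $[0,t_*]$, because $\hbar^3t_*^2\leqslant1$. For small $\lambda$, the bootstrap closes with a fixed $D$. After $t_*$, the norm $\|w_t\phi_t\|_2$ is constant. Together with \eqref{eq:free}, this proves (a).

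Let $U_\Phi$ be the propagator of $\frac12p^2+\Phi_t$. It obeys the same weighted bounds on $[0,t_*]$. By Duhamel's formula and \eqref{eq:X},
\begin{equation}\label{eq:diff}
\|w_t(U(t)-U_\Phi(t))\|\leqslant C\hbar\qquad\text{for }t\leqslant\hbar^{-1}.
\end{equation}

\subsection{Propagation of Commutators}

\begin{lemma}\label{lem:comm}
Let $t\leqslant\hbar^{-1}$, let $f\in H^2\cap L^\infty$, and let $F=U_\Phi(t)^*fU_\Phi(t)$. Then
\[
\|(\partial^jF)w_0^{-1}\|_2\leqslant C\la t\ra^jn(t)^{1/2}\|f\|_{H^2}\qquad\text{for }j=0,1,2 .
\]
Moreover, $\|[x,U_\Phi(t)BU_\Phi(t)^*]\|_2\leqslant C\hbar\la t\ra\|\partial B\|_2$ for every $B$ with $\|B\|_{H^1}<\infty$.
\end{lemma}

\begin{proof}
The case $j=0$ is \eqref{eq:disp} for $U_\Phi$. Let $F(s)=U_\Phi(s)FU_\Phi(s)^*$, so that $F(t)=f$. Let $D_x,D_J,D_p$ be $\hbar^{-1}$ times the commutators with $x,J_s,p$. These operations commute, and $D_x=D_J+sD_p$.

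Let $\mathcal D=\partial_s+\frac i\hbar[\frac12p^2+\Phi_s,\cdot]$. Then
\[
\mathcal DF(s)=0,\qquad\mathcal DJ_s=s\nabla\Phi_s,\qquad\mathcal Dp=-\nabla\Phi_s .
\]
We use the norm $|B|_s=\|BU_\Phi(s)w_0^{-1}\|_2$. It is equivalent to $\|Bw_s^{-1}\|_2$, and its derivative along a family $B(s)$ is at most $|\mathcal DB|_s$ in absolute value.

For a function $\varphi$, the kernel of $\hbar^{-1}[\varphi,B]$ is that of $D_xB$ multiplied by
\[
\int_0^1\nabla\varphi\big(y+\theta(x-y)\big)\,d\theta .
\]
Fix $x$. Since $\hbar s\leqslant1$, multiplication by this function of $y$ is bounded in the norm $\|w_s^{-1}\cdot\|_2$, by $C\|\nabla\varphi\|_{C^2}$. So \eqref{eq:Phi} gives
\begin{equation}\label{eq:mult}
\big|\hbar^{-1}[\partial^\alpha\Phi_s,B]\big|_s\leqslant C_\alpha\la s\ra^{-3}|D_xB|_s .
\end{equation}

Let $E$ stand for any component of $D_J$ or of $\la s\ra D_p$, and let $y_j(s)$ be the sum of all the norms $|E^jF(s)|_s$. These are finite at fixed $N$, by the Dyson expansion in $\Phi$. We estimate backwards in time, so that differentiating the factor $\la s\ra$ gives a favorable sign.

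The source terms for $EF(s)$ have the form $O(\la s\ra)\,\hbar^{-1}[\nabla\Phi,F(s)]$. Those for $E^2F(s)$ have the forms $O(\la s\ra)\,\hbar^{-1}[\nabla\Phi,EF(s)]$ and $O(\la s\ra^2)\,\hbar^{-1}[\nabla^2\Phi,F(s)]$. By \eqref{eq:mult},
\[
-\dot y_1\leqslant C\la s\ra^{-2}y_1,\qquad-\dot y_2\leqslant C\la s\ra^{-2}y_2+C\la s\ra^{-1}y_1 .
\]
At the final time, $y_j(t)\leqslant C\la t\ra^jn(t)^{1/2}\|f\|_{H^2}$ by \eqref{eq:free}. Gronwall's inequality gives the same bounds for $y_j(0)$, which is the first claim.

For the second claim, let $B(s)=U_\Phi(s)BU_\Phi(s)^*$. The unweighted version of \eqref{eq:mult} shows that $y=\la s\ra^{-1}\|D_JB(s)\|_2+\|D_pB(s)\|_2$ satisfies $\dot y\leqslant C\la s\ra^{-2}y$. Finally, $\|D_xB(t)\|_2\leqslant C\la t\ra y(t)$.
\end{proof}

\subsection{An Estimate Near The Fermi Surface}

The next lemma is a trace theorem for the Fermi surface. Its proof is a positive commutator argument in the spirit of Mourre \cite{Mourre}. Let $R_y=(h-iy)^{-1}$.

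\begin{lemma}\label{lem:shell}
For $\delta\geqslant\hbar$, we have $\delta\|BR_\delta\|_2^2\leqslant C\|B\|_2\|B\|_{H^1}$. In particular,
\[
\|B\,\mathbf 1(|h|\leqslant\delta)\|_2^2\leqslant C\delta\|B\|_2\|B\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Let $h_j=\partial_jh$ and $\Gamma=\sum_jh_j^2$. Admissibility and G\aa rding's inequality give $\Gamma+h^2\geqslant c>0$ for large $N$. For a large constant $\Lambda$, let
\[
\Sigma=\sup_{y\geqslant\Lambda\hbar}y\|BR_y\|_2^2<\infty .
\]
Take $\Lambda\hbar\leqslant\delta\leqslant1$, and put $\Theta=\arctan(h/\delta)=\frac12\int_{|y|>\delta}R_y\,dy$. Since $[h,h_j]=O(\hbar)$,
\[
-\sum_j(\partial_jR_y)h_j=\sum_jR_yh_jR_yh_j=R_y^2\Gamma+R_y\,O(\hbar/|y|)\,R_y .
\]
We have $-\frac12\int_{|y|>\delta}R_y^2\,dy=\delta R_\delta R_\delta^*$, and
\[
R_\delta R_\delta^*\Gamma=R_\delta\Gamma R_\delta^*+R_\delta\,O(\hbar/\delta)\,R_\delta^* .
\]
Also $|R_y|=|R_{-y}|$. It follows that
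\[
\operatorname{Re}\sum_j\tr\big(B(\partial_j\Theta)h_jB^*\big)\geqslant c\,\delta\|BR_\delta\|_2^2-\delta\|B\|_2^2-C\Sigma/\Lambda .
\]
Moving $\partial_j$ onto the other factors, we see that the left side is at most $C\|B\|_2\|B\|_{H^1}$. For $\delta>1$ we simply have $\delta\|BR_\delta\|_2^2\leqslant\|B\|_2^2$. Taking the supremum over $\delta$ and then fixing $\Lambda$ large, we get $\Sigma\leqslant C\|B\|_2\|B\|_{H^1}$. The range $\hbar\leqslant\delta\leqslant\Lambda\hbar$ follows from $\delta=\Lambda\hbar$.
\end{proof}

\subsection{The Proof of (b)}

Choose an eigenbasis of $S$ adapted to $P$. Then $\cK$ has the basis $|a\ra\la b|$, where the eigenvalues of $h$ satisfy $E_a\leqslant0\leqslant E_b$. Let $\Pi_0$ select the pairs with $E_b-E_a\leqslant\hbar$. For $j\geqslant1$, let $\Pi_j$ select those with $2^{j-1}\hbar<E_b-E_a\leqslant2^j\hbar$. Only values with $2^j\leqslant C/\hbar$ occur. Put $\chi_j=\mathbf 1(|h|\leqslant2^j\hbar)$. Every $K$ in the range of $\Pi_j$ satisfies $K=\chi_jK\chi_j$.

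We first note a simple bound. For any $K\in\cK$, \eqref{eq:factor} and \eqref{eq:disp} give
\[
|\tr(A_zK)|\leqslant\|PU^*f_z\|_2\|f'_zUK\|_2\leqslant Cn^{1/2}\|f_z'UK\|_2 .
\]
Integrating the square in $z$, we get $\|M\|^2\leqslant C\hbar^2n$. For $t\geqslant\hbar^{-1}$ this implies \eqref{eq:smooth}, because $\hbar n^{1/2}\leqslant\la t\ra^{-1}$ and $2^{-|j-l|/2}\geqslant c\la t\ra^{-1/2}$.

Now let $t\leqslant\hbar^{-1}$. By the same argument, with \eqref{eq:diff} and \eqref{eq:free}, replacing $U$ by $U_\Phi$ changes $M$ by at most $C\hbar^2n^{1/2}=C\hbar^{1/2}\la t\ra^{-3/2}$. This is acceptable, since $2^{-|j-l|/2}\geqslant c\hbar^{1/2}$. So we may take $A_z=F_zF_z'$, where $F_z=U_\Phi^*f_zU_\Phi$ and $F_z'=U_\Phi^*f'_zU_\Phi$. Fix $K=\Pi_jK$.

\emph{Low energies.} Apply Lemma \ref{lem:shell} to $B=F_zS$. By Lemma \ref{lem:comm},
\[
\|F_zP\chi_j\|_2^2\leqslant\|F_zS\chi_j\|_2^2\leqslant C2^j\hbar\la t\ra n .
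\]
Since $|\tr(A_zK)|\leqslant\|F_zP\chi_j\|_2\|F_z'K\|_2$ and $N\hbar^3=1$, we obtain
\begin{equation}\label{eq:low}
\|M\Pi_j\|^2\leqslant C2^j\la t\ra^{-2}.
\end{equation}

\emph{High energies.} Let $j\geqslant1$ and $\mathcal C=\hbar^{-1}[h,\cdot]$. We can write $K=\mathcal CK'$, with $K'=\Pi_jK'$ and $\|K'\|_2\leqslant2^{1-j}\|K\|_2$. Then
\[
|\tr(A_zK)|=|\tr((\mathcal CA_z)K')|\leqslant\|\chi_j\,\mathcal CF_z\|_2\|F_z'K'\|_2+\|(\mathcal CF_z')\chi_j\|_2\|K'F_z\|_2 .
\]
For Schwartz operators $S',S''$ and self-adjoint $B$, we have
\begin{equation}\label{eq:SS}
\|S''[S',B]\|_2+\|[S',B]S''\|_2\leqslant C\hbar\|(\partial B)w_0^{-1}\|_2 .
\end{equation}
Indeed, the first term reduces to the second by taking adjoints. For the second, insert the Fourier representation of $S'$, and use
\[
[e^{i\xi\cdot Z},B]=\int_0^1e^{i\theta\xi\cdot Z}[i\xi\cdot Z,B]e^{i(1-\theta)\xi\cdot Z}d\theta,\qquad\|w_0e^{i\xi\cdot Z}S''\|\leqslant C\la\xi\ra^2.
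\]
Now $\hbar\,\mathcal CF=S[S,F]+[S,F]S$. By \eqref{eq:SS}, the Leibniz rule and Lemma \ref{lem:comm},
\[
\|\mathcal CF_z\|_2\leqslant C\la t\ra n^{1/2},\qquad\|\mathcal CF_z\|_{H^1}\leqslant C\la t\ra^2n^{1/2},
\]
and likewise for $F_z'$. So Lemma \ref{lem:shell} gives $\|(\mathcal CF_z)\chi_j\|_2^2\leqslant C2^j\hbar N$. As $\mathcal CF_z$ is skew-adjoint, $\chi_j$ may stand on either side. Integrating in $z$, we get
\begin{equation}\label{eq:high}
\|M\Pi_j\|^2\leqslant C2^{-j}.
\end{equation}

Estimates \eqref{eq:low} and \eqref{eq:high} together are \eqref{eq:smooth}. Summing over $j$ gives $\|M\|^2\leqslant C\la t\ra^{-1}$, and this completes the proof of (b).

\subsection{The Proof of (c)}

We always have $\int\|K_z\|_2^2\,dz\leqslant N\|g\|_2^2$. So we may assume that $\delta:=\hbar\la t\ra\leqslant\frac12$. Let $\varphi$ vanish on $(-\infty,-\delta]$, equal $1$ on $[\delta,\infty)$, and be affine in between. Put $B=\varphi(h)$. By Lemma \ref{lem:shell},
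\[
\|P-B\|_2^2\leqslant\tr\mathbf 1(|h|\leqslant\delta)\leqslant2\|S\,\mathbf 1(|h|\leqslant\delta)\|_2^2\leqslant CN\delta .
\]
In the eigenbasis of $h$, the matrix of $\partial_jB$ is that of $h_j$ multiplied by the difference quotients of $\varphi$. These satisfy
\[
\frac{|\varphi(E)-\varphi(E')|}{|E-E'|}\leqslant\frac{C}{|E-i\delta|}+\frac{C}{|E'-i\delta|}.
\]
Hence $\|\partial_jB\|_2^2\leqslant C\|h_jR_\delta\|_2^2\leqslant CN/\delta$, again by Lemma \ref{lem:shell}.

Let $B_t=U_\Phi(t)BU_\Phi(t)^*$. By \eqref{eq:diff}, $\|P_t-B_t\|_2^2\leqslant CN\delta$. We have $\|K_z\|_2\leqslant\|[g_z,P_t]\|_2$ and $\int|g_z(x)-g_z(y)|^2dz\leqslant C|x-y|^2$. So Lemma \ref{lem:comm} gives
\[
\int\|K_z\|_2^2\,dz\leqslant C\|P_t-B_t\|_2^2+C\|[x,B_t]\|_2^2\leqslant CN\delta+C\hbar^2\la t\ra^2N/\delta\leqslant CN\hbar\la t\ra .
\]
This is (c), and Theorem \ref{thm:HF} is proved. \qed

\end{document}
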